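\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmb}{Theorem~B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\hC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sli}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
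\newcommand{\Ch}{\mathsf{C}}
\newcommand{\hs}{\mathfrak{h}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Rhom}{\mathrm{R}\mathcal{H}om}
\newcommand{\ext}{\mathcal{E}xt}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\cyc}{CC}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Periods and stability conditions]
{Periods and stability conditions on quantized symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth symplectic variety of dimension $2d$, projective over an affine variety,
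and let $\D$ be the derived category of holonomic modules with proper support over a
deformation quantization of $X$.
We prove that the periods $\int\lambda^d$ of characteristic cycles are the central charges of
a holomorphic family of Bridgeland stability conditions on $\D$,
where $\lambda$ runs over the entire complexified ample cone.
This applies to projective hyperk\"ahler manifolds and to smooth Hitchin moduli spaces.

For a conical symplectic resolution, we continue the family to the universal cover of
the complement $\hs_{\reg}$ of Namikawa's hyperplanes, and show that its monodromy is given by
wall-crossing functors.
Thus the period map of every conical symplectic resolution lifts to a space of stability conditions.
For surfaces, such a lift goes back to Thomas and Bridgeland.

\vskip .3cm
\noindent{\it Key words:} stability conditions, period maps, deformation quantization,
symplectic resolutions
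\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setlength\parindent{0pt}
\setlength{\parskip}{5pt}

%=========================================================
\section{Introduction}
%=========================================================
\subsection{Periods as central charges}
A guiding expectation about Bridgeland stability conditions \cite{B1}
is that period maps lift to them.
A holomorphic volume form $\Omega$ should determine a stability condition on a category of
Lagrangian branes, with central charge $L\mapsto\int_L\Omega$,
and variation of $\Omega$ should map the complex moduli space to $\Stab/\Aut$
(cf. \cite{B3,Jo}).
This expectation motivates the $q$-stability conditions of Ikeda--Qiu \cite[\S1.2, \S1.3]{IQ}.
In its classical instances \cite{Th,B2,BS,HKK,I1}, the periods either are linear in the parameters
or reduce to integrals along paths on a Riemann surface.

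In this paper we lift period maps in all dimensions, for the following categories.
Let $X$ be a smooth complex variety of dimension $2d$ with an algebraic symplectic form.
We assume that $X$ is projective over an affine variety, which may be a point.
Fix a formal quantization $\A$ of $\OO_X$ and put $\W=\A[\hbar^{-1}]$. We consider
\begin{itemize}
\item the abelian category $\hC$ of coherent $\W$-modules with proper Lagrangian support, and
\item the triangulated category $\D$ of bounded complexes of coherent $\W$-modules with
cohomology in $\hC$.
\end{itemize}
An object $E\in\D$ has a characteristic cycle $\cyc(E)$ of dimension $d$. Its \emph{periods} are
\begin{equation}\label{eq:Z}
    Z_\lambda(E)=\int_{\cyc(E)}\lambda^d,\qquad\lambda\in N^1(X)_\CC .
\end{equation}
For a real ample class $\omega$, the function $Z_\omega$ is positive on $\hC\setminus\{0\}$.
Placing all of $\hC$ in phase $0$ gives a stability condition $\sigma_\omega$,
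which we call \emph{standard}.
The question is how far $\sigma_\omega$ can be continued to complex $\lambda$.
For $d=1$, the heart $\hC$ works as long as $\Re\lambda$ is ample.
For $d\ge2$, the set $Z_\lambda(\hC)$ need not lie in a half-plane,
and one has to rule out that a stable object becomes massless along the way.

\subsection{Symplectic resolutions}
Suppose that $X$ is a conical symplectic resolution, such as a Nakajima quiver variety,
a Slodowy variety or the Hilbert scheme of points on a resolved Kleinian singularity.
It has a universal deformation over $\hs=H^2(X,\CC)$.
The symplectic form of the fibre $X_\lambda$ has class $\lambda$,
and $X_\lambda$ is affine exactly when $\lambda$ lies in the complement $\hs_{\reg}$
of finitely many hyperplanes \cite{Na}.
So \eqref{eq:Z} is the period of the holomorphic volume form of $X_\lambda$.
The role of the complex moduli space is played by $\hs_{\reg}/W$, where $W$ is Namikawa's Weyl group.

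For $d=1$ this is the space $\hs_{\reg}/W$ of an ADE root system.
Thomas \cite{Th} (in type $A$) and Bridgeland \cite{B2} showed that it is covered by
a space of stability conditions.
This is the case $N=2$ of the correspondence \cite[(1.2)]{IQ}.
Ikeda--Qiu vary the Calabi--Yau dimension while keeping the root system.
Here we pass instead to arbitrary symplectic resolutions.

\subsection{Mirror symmetry}
The category $\D$ is expected to model the part of the Fukaya category of $X$,
taken for the real part of the symplectic form,
that is generated by compact holomorphic Lagrangians (cf. \cite{SV,CKNS}).
From this point of view our theorems establish the above expectation in the algebraic model.
Related stability conditions are proposed on physical grounds by Aganagic \cite{Ag}.
We neither prove nor use a comparison with Floer theory,
and we make no claim about special Lagrangian representatives.
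We also treat ordinary periods only, and not their twisted versions with a parameter $s$.

\subsection{Related work and method}
Anno--Bezrukavnikov--Mirkovi\'c \cite{ABM} attached t-structures to the real chambers of a
polynomial central charge, under the name of real variations of stability.
They also constructed stability conditions on coherent sheaves on Slodowy varieties.
Wall-crossing functors for quantized symplectic resolutions come from
Braden--Proudfoot--Webster \cite{BPW}.
Their perversity, and its link to duality, are due to Bezrukavnikov--Losev \cite{BL} and Losev \cite{Lo}.
These results concern the real locus of the parameter space.

Our input away from the real locus is Li's construction of stability conditions on
projective space \cite{Li}, together with the properties proved in \cite{LLL}.
We move these stability conditions from $\OO_X$-modules to $\W$-modules
by elementary modifications in the manner of Langton \cite{La}
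(cf. \cite{BLM} for commutative families).
They exist only at large volume.
However, the periods are homogeneous, so every $\lambda$ in the complexified ample cone
is a large volume class up to scale.
The main work is to obtain estimates on masses that survive the limit of infinite volume.
For this we use a Schwarz lemma for families of stability conditions,
proved by the rescaling method of Zalcman and Brody.
Large volume estimates for bounded families of sheaves also appear in \cite{Xu}.

\subsection{Content}
In Section~\ref{sec:fam} we prove the Schwarz lemma and the estimates on projective space.
In Section~\ref{sec:quant} we show that stability conditions pass to quantizations
(Theorem~\ref{thm:generic}).
In Section~\ref{sec:tube} we deduce the following.

\begin{thma}
For every $X$ and $\A$ as above, there is a unique continuous map
\[
    \Amp(X)+\bi N^1(X)_\RR\longrightarrow\Stab\D,\qquad
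    \lambda\longmapsto\sigma_\lambda=(Z_\lambda,\sli_\lambda),
\]
with central charges \eqref{eq:Z}, such that $\sigma_\lambda$ is standard for real $\lambda$.
This map is holomorphic, and $\hC\subset\sli_\lambda[-d/2,d/2]$.
\end{thma}

In Section~\ref{sec:wall} we glue these families across walls.

\begin{thmb}
Let $X$ be a conical symplectic resolution and $\A$ its $\CC^*$-equivariant quantization
with an arbitrary parameter $c_0\in\hs$.
Then the family of Theorem~A extends to a holomorphic map
\[
    \widetilde{\hs}_{\reg}\longrightarrow\Stab\D
\]
on the universal cover of $\hs_{\reg}$, with central charges \eqref{eq:Z}.
Each deck transformation acts on this family through a composite of wall-crossing equivalences
and their inverses.
If $c_0$ is integral, the family descends to a map
$\hs_{\reg}/W\to\Stab\D/\Aut\D$.
\end{thmb}

%=========================================================
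\section{Holomorphic families of stability conditions}\label{sec:fam}
%=========================================================
\subsection{Conventions}
A stability condition $\sigma=(Z,\sli)$ is always taken with respect to a homomorphism $v$
from the Grothendieck group to a lattice $\Gamma$ of finite rank.
We require a \emph{support constant}, that is, a number $C$ with
$\|v(E)\|\le C|Z(E)|$ for all semistable $E$.
We write $m(E)$ for the mass of $E$ and $\phi^\pm(E)$ for its extreme phases.
The \emph{phases of $E$} are those of its Harder--Narasimhan (HN) factors.
The distance $\dist(\sli,\sli')$ is the infimum of all $\epsilon$ with
$\sli(\phi)\subset\sli'[\phi-\epsilon,\phi+\epsilon]$ for every $\phi$.
For $x\in\RR$, the \emph{rotation} $\sigma\langle x\rangle$ multiplies $Z$ by $e^{\bi\pi x}$
and adds $x$ to all phases.
We use the following facts.
\begin{itemize}
\item[(S1)] The central charge map is a local homeomorphism of Hausdorff spaces,
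so a lift of a connected family is determined by one of its members.
If $\sigma$ has support constant $C$, the ball of radius $1/(2C)$ about $Z$ lifts through $\sigma$,
with support constant $2C$ \cite{B1,Bay}.
\item[(S2)] A stable object stays stable under small deformations.
On a connected component, any two slicings are at finite distance,
and any two mass functions have bounded ratio \cite{B1,BS}.
\item[(S3)] For an exact triangle $F\to E\to Q$ we have $m(E)\le m(F)+m(Q)$ \cite{I2}.
\end{itemize}
The letters $C$ and $\kappa$ denote positive constants that may change from line to line.

\subsection{A Schwarz lemma}
Let $\sigma_t=(Z_t,\sli_t)$ be a holomorphic family over an open subset of $\CC$. Put
\[
    g(t)=\sup\bigl\{\,|\partial_tZ_t(E)/Z_t(E)|\ \bigm|\ E\text{ is $\sigma_t$-semistable}\,\bigr\}.
\]
This function is locally bounded by (S1).

\begin{lemma}\label{lem:sub}
For $E\neq0$, the functions $\pi\phi_t^+(E)$, $-\pi\phi_t^-(E)$ and $\log m_t(E)$ are subharmonic.
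Along a path, each of them changes by at most the length of the path times
the supremum of $g$ on it.
\end{lemma}
\begin{proof}
Fix $t_0$. Let $F_1,\dots,F_r$ be the HN factors of $E$ at $t_0$ and $S_k$ all of their
stable factors, with $S_1\subset F_1$.
For $t$ near $t_0$, the $S_k$ are stable and the ranges of phases of the $F_j$ are disjoint. Hence
\[
    \phi_t(S_1)\le\phi_t^+(E)\le\max_k\phi_t(S_k),\qquad
    \sum_j|Z_t(F_j)|\le m_t(E)\le\sum_k|Z_t(S_k)|,
\]
with equalities at $t_0$.
The function $\phi_t(S_1)$ is harmonic and $\log\sum_j|Z_t(F_j)|$ is subharmonic.
This gives the mean value inequality at $t_0$.
The two-sided bounds show that the Dini derivatives at $t_0$ are bounded by $g(t_0)$.
The case of $\phi^-$ is dual.
\end{proof}

\begin{lemma}\label{lem:schwarz}
Suppose that $\sigma_t$ is defined for $|t-t_0|<r$ and that $\dist(\sli_t,\sli_{t'})\le\delta$
for all $t,t'$. Then $g(t_0)\le C/r$, where $C$ depends only on $\delta$.
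\end{lemma}
\begin{proof}
We may take $t_0=0$ and $r=1$.
Suppose there are families, possibly on different categories, with $g_k(0)\to\infty$.
Choose $t_k$ at which $(\frac12-|t|)g_k(t)$ is at least half of its supremum over $|t|<\frac12$.
On the disc of radius $r_k=\frac12(\frac12-|t_k|)$ about $t_k$ we have $g_k\le4g_k(t_k)$,
and $r_kg_k(t_k)\to\infty$.
After an affine change of parameter we may therefore assume that $g_k(0)=1$ and
that $g_k\le4$ on discs exhausting $\CC$.

Choose $E_k$, semistable at $t=0$ of phase $\phi_k$, with $|\partial_t\log Z_t(E_k)|\ge\frac12$ there.
The functions $\pm(\phi_t^\pm(E_k)-\phi_k)$ are subharmonic, uniformly Lipschitz,
bounded by $\delta$, and zero at the origin.
A bounded subharmonic function on $\CC$ is constant, so they tend to zero uniformly on the unit disc.
Therefore $\log(Z_t(E_k)/Z_0(E_k))$ is holomorphic on that disc for large $k$,
and its imaginary part tends to zero uniformly.
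Its derivative at the origin then tends to zero, which is a contradiction.
\end{proof}

\subsection{Estimates on projective space}
Let $h$ be the hyperplane class of $\PP^n$.

\begin{theorem}[\cite{Li,LLL}]\label{thm:Li}
There is a continuous family $\varsigma_t=(Z_t,\sli_t)$, $\Im t>0$, of stability conditions on
$\D^b(\PP^n)$ with respect to $K(\PP^n)$, with $Z_t=-\int e^{-th}\ch$, such that
\begin{itemize}
\item[(i)] all skyscraper sheaves lie in $\sli_t(1)$;
\item[(ii)] $\sli_{t+1}(\phi)=\sli_t(\phi)\otimes\OO(1)$;
\item[(iii)] $\sli_t(\phi)\otimes\OO(-1)\subset\sli_t(\le\phi)$;
\item[(iv)] for each $t$ there is $C_t$ with $\dim H^*(\PP^n,E)\le C_t\,m_t(E)$ for all $E$.
\end{itemize}
\end{theorem}

Up to positive rescalings of $t$ and $Z_t$, this is the family $\sigma^{a,b}_{\PP^n}$ of \cite{LLL},
which descends from the $n$-th power of an elliptic curve.
Property (ii) holds because on that power a stability condition is determined by
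its central charge and the phase of points \cite{LMPSZ}.
Property (iii) is the Bayer property.
Property (iv) is the mass-Hom bound \cite[Theorem~1.3]{LLL};
by Serre duality, a semistable object has hypercohomology in a bounded number of degrees.

For a smooth quasi-projective variety $Y$, let $\D_c(Y)\subset\D^b(Y)$ consist of the complexes
with proper support, and put $\DD=\Rhom(-,\omega_Y[\dim Y])$.

\begin{lemma}\label{lem:geom}
Consider a stability condition on $\D_c(Y)$ with all skyscraper sheaves in $\sli(1)$.
Then $\sli(0,1]\subset\D_c(Y)^{[-\dim Y,0]}$.
Every nonzero sheaf $G$ with proper support satisfies $\phi^+(G)\le1$ and $\phi^-(\DD G)\ge1$.
\end{lemma}
\begin{proof}
If $E\in\sli(>1)$, then $\Hom(E,\OO_y[k])=0$ for all $y$ and all $k\le0$.
So $E$ lies in degrees $\le-1$ and $\Hom(E,G)=0$.
Dually, if $E\in\sli(<1)$, then $\DD E$ lies in degrees $\le-1$.
So $\Hom(\DD G,E)=0$ and $E$ lies in degrees $\ge1-\dim Y$.
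\end{proof}

For $E\in\D^b(\PP^n)$ with $\dim\supp E\le j$, let $\deg_jE\ge0$ be the sum of
the degrees of the $j$-dimensional support cycles of all its cohomology sheaves.

\begin{proposition}\label{pp:est}
There are constants $a_1\ge1$, $C$ and $\kappa$, depending only on $n$, such that the following hold
for $0\le j\le n$.
\begin{enumerate}
\item $g(t)\le C/\Im t$.
\item If $\Im t\ge a_1$ and $\dim\supp E\le j$, then $m_t(E)\ge\kappa\,(\Im t)^j\deg_jE$.
\item Suppose that $\dim H^*(E(b))\le K(R+|b|)^j$ for all $b\in\ZZ$, where $R\ge1$.
Then $m_t(E)\le CK(R+|t|)^j$ for $\Im t\ge a_1$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By Lemma~\ref{lem:geom}, the distances between the $\sli_t$ are uniformly bounded.
Apply Lemma~\ref{lem:schwarz}.

(2) We first make (iv) uniform. Let $t=\bi a$ with $a$ large, and let $F\in\sli_t(\phi)$.
By (1) there is $\epsilon>0$ such that, for $|z-t|\le\epsilon a$,
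the $\varsigma_z$-phases of $F$ are within $\frac14$ of $\phi$ and
its mass changes by a bounded factor.
So $f(z)=\log(Z_z(F)/Z_t(F))$ is uniformly bounded there, and $f''=O(a^{-2})$ on $[t,t+1]$.
By (ii) and (iii) we have $\Im f(t+1)\le0$. Hence
\[
    \partial_a\log|Z_{\bi a}(F)|=-\Im f'(t)\ge-Ca^{-2}.
\]
Applying this to HN factors, as in Lemma~\ref{lem:sub}, gives the same bound for
the lower right Dini derivative of $\log m_{\bi a}(E)$, for every $E$.
Since $a^{-2}$ is integrable, $m_{\bi a}\ge\kappa\,m_{\bi a_1}$ for $a\ge a_1$, once $a_1$ is large. Thus
\begin{equation}\label{eq:MH}
    \dim H^*(E)\le C\,m_{\bi a}(E)\qquad\text{for all $E$ and all }a\ge a_1 .
\end{equation}
To prove (2) we may assume $0\le\Re t\le1$, by (ii). Put $a=\Im t$ and $k=\lceil a\rceil$.
Let $Y$ be the intersection of $j$ general hypersurfaces of degree $k$.
It meets $\supp E$ in finitely many points, at which each cohomology sheaf of $E$ is
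zero or Cohen--Macaulay of dimension $j$.
The Koszul resolution of $\OO_Y$ and \eqref{eq:MH} give
\[
    k^j\deg_jE=\dim H^*(E\otimes^{\mathrm L}\OO_Y)
    \le\sum_{l=0}^j\binom jl\dim H^*(E(-lk))
    \le C\sum_{l=0}^j m_{\bi a+lk}(E).
\]
The points $\bi a+lk$ are at horizontal distance $O(a)$ from $t$.
By (1), the last sum is at most $C\,m_t(E)$.

(3) Beilinson's resolution and (S3) give $m_t(E)\le C\sum_{l=0}^n\dim H^*(E(-l))$
for $t\in[0,1]+\bi a_1$. By (ii), the required bound holds on the line $\Im t=a_1$.
The function $\log m_t(E)-j\log|t+\bi R|$ is subharmonic.
It is at most $\log(CK)$ on that line, and by (1) it grows at most logarithmically above it.
The Phragm\'en--Lindel\"of principle completes the proof.
\end{proof}

\subsection{Inducing}
Let $X\subset\PP^n\times\mathbb{A}^r$ be a smooth closed subvariety.
The projection $p\colon X\to\PP^n$ is affine.
The following argument is due to Polishchuk \cite{Po}, and is applied to closed embeddings in \cite{Li}.

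\begin{lemma}\label{lem:induce}
There is $a_2\ge a_1$ such that, for $\Im t\ge a_2$, the central charge $Z_t\circ p_*$ and
the categories $\{E\mid p_*E\in\sli_t(\phi)\}$ form a stability condition on $\D_c(X)$.
The functor $p_*$ preserves masses and phases.
\end{lemma}
\begin{proof}
The sheaf $\OO_X$ has a finite resolution on $\PP^n\times\mathbb{A}^r$ that starts with $\OO$
and continues with sums of line bundles $\OO(-k)$.
Put $\cU=\sli_t(>\phi)$.
By Proposition~\ref{pp:est}(1), for $\Im t\gg0$ we have $\cU\otimes\OO(-k)[1]\subset\cU$
for all $\phi$ and all $k$ that occur.

Equip the unbounded quasi-coherent derived categories of $\PP^n$ and $X$ with the t-structures
generated by $\cU$ and $p^*\cU$ \cite{AJS}.
The first one extends the given t-structure on $\D^b(\PP^n)$.
The functor $p_*$ preserves coaisles by adjunction.
It preserves aisles, since the resolution shows that $p_*p^*\cU=\cU\otimes p_*\OO_X$ lies in the aisle.
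So $p_*$ commutes with truncation.
It is also conservative, and $p_*E\in\D^b(\PP^n)$ if and only if $E\in\D_c(X)$.
Truncating successively at the phases of $p_*E$ gives the HN filtration of $E$.
The support property is inherited.
\end{proof}

%=========================================================
\section{Stability conditions on quantizations}\label{sec:quant}
%=========================================================
\subsection{Models and elementary modifications}
From now on $X$ is as in the introduction.
A \emph{quantization} $\A$ is a Zariski sheaf of flat, $\hbar$-adically complete $\CC[[\hbar]]$-algebras
with $\A/\hbar\A=\OO_X$, whose commutator divided by $\hbar$ induces the Poisson bracket.
We refer to \cite[Chapter~1]{KS} for coherent $\A$-modules.
Write $\gr E=\OO_X\otimes^{\mathrm L}_\A E$ for the \emph{reduction} of a complex $E$.

Let $\D^b(\W)$ be obtained from $\D^b_{\mathrm{coh}}(\A)$ by inverting $\hbar$ in all morphism spaces.
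It inherits a bounded t-structure, and the objects of its heart are called coherent $\W$-modules.
A \emph{model} is an object of $\D^b_{\mathrm{coh}}(\A)$ with proper support.
Let $\D_c(\W)\subset\D^b(\W)$ consist of the objects isomorphic to a model.
A \emph{lattice} is a model that is a module without $\hbar$-torsion.
The reduction of a torsion module has class zero,
so $\gr$ induces a map $K(\D_c(\W))\to K(\D_c(X))$.

\begin{construction}\label{con:mod}
Let $E$ be a model and $F\to\gr E\to Q$ an exact triangle in $\D_c(X)$.
View $Q$ as a complex of $\A$-modules, and let $E'$ be the fibre of $E\to Q$.
It is another model of the same object.
The triangle $Q[1]\to\gr Q\to Q$ and the octahedral axiom give a triangle
\begin{equation}\label{eq:mod}
    Q\longrightarrow\gr E'\longrightarrow F\xrightarrow{\ e\ }Q[1],
\end{equation}
and the map $\gr E'\to\gr E$ is the composite through $F$.
If $e=0$, a splitting gives a triangle $F\to\gr E'\to Q$, and we can repeat the construction.
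\end{construction}

\begin{lemma}\label{lem:lift}
If Construction~\ref{con:mod} can be repeated indefinitely, then
$F\to\gr E\to Q$ is the reduction of a triangle of models.
\end{lemma}
\begin{proof}
Let $\widehat F$ be the homotopy limit of the tower $\cdots\to E''\to E'\to E$.
Reduction commutes with products.
From its second term on, the reduced tower is $F\oplus Q$ with transition maps $\mathrm{id}\oplus0$.
So $\gr\widehat F\to\gr E$ is the given map $F\to\gr E$.

By Nakayama's lemma the terms of the tower lie in a fixed range of degrees,
so $\widehat F$ is bounded below.
It is cohomologically complete, being a limit of such complexes.
A cohomologically complete complex that is bounded below and has coherent reduction
is coherent \cite[Theorem~1.6.4]{KS}.
Nakayama's lemma now shows that $\widehat F$ is bounded and has proper support.
\end{proof}

\subsection{Passing to the generic fibre}

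\begin{theorem}\label{thm:generic}
Let $\sigma=(Z,\sli)$ be a stability condition on $\D_c(X)$.
Let $\sli^\hbar(\phi)$ consist of the objects having a model with reduction in $\sli(\phi)$.
Then $\sigma^\hbar=(Z\circ\gr,\sli^\hbar)$ is a stability condition on $\D_c(\W)$.
For every model $E$, the $\sigma^\hbar$-phases of $E$ lie in $[\phi^-(\gr E),\phi^+(\gr E)]$, and
\[
    m_{\sigma^\hbar}(E)\le m_\sigma(\gr E).
\]
Every object has a model for which equality holds.
\end{theorem}
\begin{proof}
The support property and the compatibility of phases with the central charge are inherited.
Let $E_1,E_2$ be models with semistable reductions of phases $\phi_1>\phi_2$.
The complex $\RHom(E_1,E_2)$ is complete, and its reduction $\RHom(\gr E_1,\gr E_2)$ is
finite-dimensional and lies in positive degrees. Hence $\Hom(E_1,E_2)=0$.

Now let $E$ be a model with $\gr E\in\sli[a,b]$ and $m(\gr E)\le\mu$.
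We claim that the same object has a model filtered by models whose reductions are semistable,
with strictly decreasing phases in $[a,b]$ and total mass at most $\mu$.
This implies all the remaining assertions.
The masses of nonzero objects are bounded below, so we may use induction on $\mu$.
We may also assume that $E\ne0$ in $\D_c(\W)$.

Consider all models of $E$ satisfying the two bounds.
For each of them let $F$ be the top HN factor of the reduction and $\phi$ its phase.
By the support property, the pair $(\phi,|Z(F)|)$ takes finitely many values.
Replace $E$ by a model for which it is lexicographically minimal.
If $\gr E=F$ we are done.
Otherwise apply Construction~\ref{con:mod} to $F\to\gr E\to Q$.
By \eqref{eq:mod} and (S3), we have $\gr E'\in\sli[a,\phi]$ and $m(\gr E')\le\mu$.

Take cohomology with respect to the heart $\sli[\phi,\phi+1)$.
Then $Q[1]$ lies in degrees $\ge0$, so $e$ amounts to a map $F\to H^0(Q[1])$.
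Its kernel is the HN factor of $\gr E'$ of phase $\phi$.
If $e\neq0$, this kernel is zero or has smaller mass than $F$, contrary to minimality.
So $e=0$, and $E'$ is again minimal.
The construction therefore repeats indefinitely.

Lemma~\ref{lem:lift} gives a triangle of models $\widehat F\to E\to\widehat Q$ with outer reductions
$F$ and $Q$. Apply the induction hypothesis to $\widehat Q$, with the interval $[a,\phi^+(Q)]$.
After multiplication by a power of $\hbar$, the connecting map $\widehat Q\to\widehat F[1]$ is defined on
the new model of $\widehat Q$. Its fibre is the required model of $E$.
\end{proof}

\subsection{Holonomic modules}
The support of a lattice is coisotropic \cite{Ga}, so its components have dimension at least $d$.
The category $\hC$ consists of the modules having a lattice with support of dimension at most $d$.
For $M\in\hC$, the characteristic cycle $\cyc(M)$ is the $d$-cycle of the reduction of any lattice.
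It is additive, and effective and nonzero if $M\ne0$. In particular $\hC$ has finite length.

We take $\Gamma$ to be the lattice of integral symmetric $d$-linear forms on $N^1(X)$,
and $v(E)$ to be the intersection form of $\cyc(E)$. For an ample class $\omega$ put
\[
    \ell_\omega(E)=\sum_iZ_\omega(H^i(E)),\qquad E\in\D .
\]
The degree of an effective cycle bounds its intersection numbers with fixed divisors,
so $\|v(E)\|\le C\ell_\omega(E)$.
Thus $\sigma_\omega$ has the support property. Its mass function is $\ell_\omega$.

\begin{lemma}\label{lem:models}
Every $M\in\hC$ has a lattice whose reduction is pure of dimension $d$.
It also has a model with reduction $(\DD G)[-d]$, where $G$ is a sheaf supported on $\supp M$.
\end{lemma}
\begin{proof}
Let $M_0$ be a lattice and $F=\gr M_0$.
Then $\ext^i(M_0,\A)/\hbar$ embeds in $\ext^i(F,\OO_X)$.
This sheaf vanishes for $i<d$, is pure for $i=d$, and has dimension less than $d$ for $i>d$.
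Hence $M_0^\vee=\ext^d(M_0,\A)$ is a right lattice with pure reduction $G$,
and all the other $\ext^i(M_0,\A)$ are $\hbar$-torsion.
By biduality, $\Rhom(M_0^\vee,\A)[d]$ is a model of $M$.
Its reduction is $(\DD G)[-d]$, as $\omega_X$ is trivial.
The same argument for $M_0^\vee$ shows that $M_0^{\vee\vee}$ is a lattice of $M$ with pure reduction.
\end{proof}

\begin{lemma}\label{lem:RR}
Let $F$ be the reduction of a lattice of $M\in\hC$, and $L$ a line bundle.
Then $\chi(F\otimes L)$ depends only on $L$ and on the class of $\cyc(M)$ in $H_{2d}(X,\QQ)$.
\end{lemma}
\begin{proof}
This follows from the Riemann--Roch theorem of Bressler--Nest--Tsygan
(cf. \cite{Bar} for smooth supports).
The quantization arises from Fedosov's construction \cite{BK}, so we may pass to its analytification.
Let $\Lambda=\supp M$.
The trace density maps the negative cyclic complex of $\A$ to
$\CC((\hbar))_X[2d][[u]]$, where $u$ has degree $2$.
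So it sends the Chern character of the lattice into
$\prod_{k\ge0}H^{2d-2k}_\Lambda(X,\CC((\hbar)))$.
By \cite[Theorem~6.1.1]{BNT}, the image equals $\ch_\Lambda(F)\cup\gamma$.
Here $\gamma=\sqrt{\td X}\,e^\theta$, and $\theta$ is the characteristic class of $\A$.
As $H^i_\Lambda=0$ for $i<2d$, we obtain $\ch_\Lambda(F)=[\cyc(M)]\cup\gamma^{-1}$.
Now apply the Hirzebruch--Riemann--Roch formula.
\end{proof}

Fix an embedding $X\subset\PP^n\times\mathbb{A}^r$.
We write $h$ also for the pull-back of the hyperplane class, and put $\ell=\ell_h$.
Proper effective $d$-cycles of bounded degree lie in finitely many homology classes.
So for bounded $\ell(M)$, the function $L\mapsto\chi(F\otimes L)$ belongs to a finite set.

\begin{proposition}\label{pp:bounded}
Fix $\mu>0$ and a line bundle $L$.
There is $K$ such that every simple $M\in\hC$ with $\ell(M)\le\mu$ has a lattice whose reduction
$F$ satisfies
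\[
    \dim H^*(X,F\otimes L^{-R}(b))\le K(R+|b|)^d\qquad\text{for all integers $R\ge1$ and $b$}.
\]
\end{proposition}
\begin{proof}
We follow Langton's argument (cf. \cite[\S2.B]{HL}).
For a lattice with pure reduction, consider the slope and the multiplicity of
the maximal destabilizing subsheaf $F_0$.
Choose a lattice for which this pair is lexicographically minimal,
and suppose that the quotient $Q_0$ by $F_0$ is nonzero.
The modified lattice has pure reduction, which is an extension of $F_0$ by $Q_0$.
By minimality, its maximal destabilizing subsheaf $F_1$ embeds in $F_0$,
with cokernel of dimension at most $d-2$.
Iterating, we get pure sheaves $Q_0\subset Q_1\subset\cdots$ with a common reflexive hull.
This chain becomes stationary, and from then on $F_{k+1}\cong F_k$ splits \eqref{eq:mod}.
Lemma~\ref{lem:lift} then gives a proper nonzero submodule of $M$, which is impossible.
So we can choose $F$ slope semistable.

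The HN filtration of $p_*F$ is preserved by the coordinates of $\mathbb{A}^r$,
so $p_*F$ is slope semistable too.
It has one of finitely many Hilbert polynomials, by Lemma~\ref{lem:RR}.
Hence the sheaves $p_*F$ form a bounded family \cite[Theorem~1.1]{Si}.
So do the sheaves $F$, which are given by $p_*F$ and $r$ of its endomorphisms.
For a single sheaf of dimension at most $d$, the stated bound is the usual one,
proved by induction on $d$ using very ample divisors.
Noetherian induction on the base makes it uniform in a bounded family.
\end{proof}

%=========================================================
\section{The complexified ample cone}\label{sec:tube}
%=========================================================
We prove Theorem~A in four steps.
In the first three we fix a very ample class $h$ as above, and a line bundle $L$ with class $B$.

\subsection*{Step I. Large volume}
Let $\Im t>0$, and let $R$ be an integer with $R\Im t\ge a_2$.
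By Lemma~\ref{lem:induce}, we can pull back $\varsigma_{Rt}$ to $\D_c(X)$
along $E\mapsto p_*(E\otimes L^{-R})$.
Apply Theorem~\ref{thm:generic}, rotate by $d-1$, and multiply the central charge by $d!\,R^{-d}$.
We obtain a stability condition $\tau_t^R=(Z_t^R,\sli_t^R)$ on $\D_c(\W)$, with mass $m_t^R$.

\begin{lemma}\label{lem:large}
Fix $t$ and $\mu>0$. The following hold for all large $R$, with $C$ independent of $t$, $\mu$ and $R$.
\begin{enumerate}
\item $\hC\subset\sli_t^R[0,d]$.
\item For $M\in\hC$ with $\ell(M)\le\mu$, the mass $m_t^R(M)$ is bounded independently of $M$ and $R$.
\item If $m_t^R(E)\le\mu$, then $E\in\D$ and $\ell(E)\le C(\Im t)^{-d}\,m_t^R(E)$.
\item $Z_t^R(E)\to Z_{B+th}(E)$ as $R\to\infty$, uniformly for $E\in\D$ with $\ell(E)\le\mu$.
\item $\dist(\sli_t^R,\sli_{t'}^R)$ is at most $C$ times the hyperbolic distance from $t$ to $t'$,
whenever both slicings are defined.
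\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply Lemma~\ref{lem:geom} to the two models of Lemma~\ref{lem:models}.
Before the rotation, they bound the phases from above by $1$ and from below by $1-d$.
Part (2) follows from Propositions~\ref{pp:bounded} and \ref{pp:est}(3) for simple $M$,
and from (S3) in general.

For (3), take a model $E$ for which equality holds in Theorem~\ref{thm:generic}.
Its reduction has mass $O(R^d)$ before rescaling.
By Proposition~\ref{pp:est}(2), a support of dimension greater than $d$ would force mass
at least $\kappa(R\Im t)^{d+1}$. So $\dim\supp E\le d$ for large $R$.
The reduction of the lattice $H^i(E)/\text{torsion}$ is a subquotient of $H^i(\gr E)$.
Hence $E\in\D$ and $\ell(E)\le\deg_dp_*(\gr E\otimes L^{-R})$.
Now use Proposition~\ref{pp:est}(2) with $j=d$.

For (4), let $F$ be the reduction of a lattice of $M\in\hC$, and $P(R,x)=\chi(F\otimes L^{-R}(x))$.
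This polynomial has top degree part $Z_{xh-RB}(M)/d!$.
By Lemma~\ref{lem:RR}, only finitely many such polynomials occur for $\ell(M)\le\mu$.
Writing $\td(\PP^n)^{-1}=\sum u_kh^k$ with $u_0=1$, we get
\[
    Z_t^R(M)=(-1)^d\,d!\,R^{-d}\sum_ku_k\,(\partial_x^kP)(R,-Rt)=Z_{B+th}(M)+O(1/R).
\]
Part (5) follows from Proposition~\ref{pp:est}(1),
because neither Lemma~\ref{lem:induce} nor Theorem~\ref{thm:generic} increases the distance of slicings.
\end{proof}

\subsection*{Step II. The limit}
For fixed $R$, the HN factors of an object of $\D$ need not lie in $\D$.
We therefore take the limit on an ultrapower.
Fix a non-principal ultrafilter on the positive integers.
In Steps II and III, limits and the words `almost all' refer to it.

Let $\D^*$ be the category of sequences $(E_R)$ in $\D$ for which $\ell(E_R)$ and
the degrees of the nonzero cohomologies are bounded.
Its morphism spaces are the ultraproducts of the spaces $\Hom(E_R,E'_R)$.
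It is triangulated, a triangle being exact when almost all of its terms are.
The sequences in $\hC$ form the heart $\hC^*$ of a bounded t-structure.
The class $v(E_R)$ is the same for almost all $R$, which defines $v\colon K(\D^*)\to\Gamma$.

\begin{lemma}\label{lem:limit}
Let $\rho^R=(Z^R,\sli^R)$ be stability conditions on $\D$, or on $\D_c(\W)$. Assume that
\begin{itemize}
\item a sequence of objects has bounded masses and phases, for almost all $R$,
if and only if it defines an object of $\D^*$;
\item there is $C$ such that $\ell(E_R)\le C\,m^R(E_R)$ for almost all $R$, for each such sequence;
\item there is $Z\in\Hom(\Gamma,\CC)$ with $\lim Z^R(E_R)=Z(v(E))$ for all $E\in\D^*$.
\end{itemize}
Then $Z$ and the categories $\sli^*(\phi)=\{(E_R)\mid\lim\phi^\pm(E_R)=\phi\}\cup\{0\}$
form a stability condition $\rho^*$ on $\D^*$.
Its masses and extreme phases are the limits of those for $\rho^R$.
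\end{lemma}
\begin{proof}
The vanishing of morphisms is clear.
Let $E\in\D^*$. The HN factors of $E_R$ have bounded masses and phases.
The second hypothesis, applied to the lightest one, bounds their masses below by $1/C$.
So their number is bounded, and is the same for almost all $R$.
We obtain a filtration in $\D^*$ whose factors have weakly decreasing limit phases.
Merging factors of equal limit phase gives an HN filtration.
For $0\ne E\in\sli^*(\phi)$ we have $Z(E)=e^{\bi\pi\phi}\lim m^R(E_R)$,
and this limit is at least $\lim\ell(E_R)/C$.
This gives both positivity and the support property.
\end{proof}

The sequence $\tau_t^R$ satisfies these hypotheses by Lemma~\ref{lem:large}.
To see that bounded phases give bounded cohomological degrees,
let $i\le i'$ be the extreme degrees of $E\in\D$.
The nonzero maps $H^i(E)[-i]\to E$ and $E\to H^{i'}(E)[-i']$ show that
$\phi^+(E)\ge-i$ and $\phi^-(E)\le d-i'$.
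So we get stability conditions $\tau_t^*$ on $\D^*$ with central charge $Z_{B+th}$,
for every $t$ in the upper half-plane.
They vary continuously by Lemma~\ref{lem:large}(5).

By (S2), Lemma~\ref{lem:limit} also applies to a constant sequence $\sigma$
in the connected component of $\sigma_h$ in $\Stab\D$.
The resulting map $\sigma\mapsto\sigma^*$ is continuous.

\subsection*{Step III. Rational directions}
Write $t=|t|e^{\bi\pi\theta}$ with $0<\theta<1$, and put $z=1/t$.
Let $\rho_z$ be $\tau_t^*\langle-d\theta\rangle$, with its central charge divided by $|t|^d$.
This central charge is $Z_{h+zB}$.
By Lemma~\ref{lem:large}, $\rho_z$ has support constant $C(\sin\pi\theta)^{-d}$, and
\begin{equation}\label{eq:window}
    \text{the $\rho_z$-phases of all objects of $\hC^*$ lie in }[-d\theta,\,d-d\theta].
\end{equation}
On a sector $\epsilon\le\theta\le1-\epsilon$ the support constants are bounded.
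By (S1), $\rho_z$ converges as $z\to0$ in this sector.
The sectors are nested, so the limit $\rho_0$ is independent of $\epsilon$.
Therefore \eqref{eq:window} holds for $\rho_0$ with \emph{every} $\theta\in(0,1)$.
Letting $\theta$ tend to $0$ and to $1$, we see that $\hC^*$ lies in phase $0$.
That is, $\rho_0=\sigma_h^*$.

Now fix $z$ with $\Im z<0$.
Let $\sigma(u)$, $0\le u<u_0$, be the maximal lift to $\Stab\D$ of the path $u\mapsto Z_{h+uzB}$
starting at $\sigma_h$. By uniqueness of lifts, $\sigma(u)^*=\rho_{uz}$.
Taking constant sequences of objects, we see that a support constant for $\rho_{uz}$ is one for $\sigma(u)$.
If $u_0$ were finite, these constants would be bounded, and (S1) would extend the lift.
So $u_0=\infty$.

These radial lifts depend continuously on $z$.
They form a holomorphic family $\sigma_{h+zB}$ in $\Stab\D$ over the half-plane $\Im z<0$,
and \eqref{eq:window} holds for it with $\hC$ in place of $\hC^*$.
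In particular, its slicings are within distance $d$ of the standard one.

\subsection*{Step IV. Arbitrary directions}
The constants of Step~I depend on $h$, but the last bound does not.
Let $\Sigma$ be a closed ball in $\Amp(X)+\bi N^1(X)_\RR$.
For $\lambda=\omega+\bi B\in\Sigma$, consider the path $u\mapsto Z_{\omega+\bi uB}$, $0\le u\le1$.
By (S1) there is $\epsilon>0$, depending only on $\Sigma$, such that it lifts from $\sigma_\omega$
over $[0,\epsilon]$ with masses $m_u\ge\kappa\,\ell_\omega$.

Suppose that $\lambda$ is rational.
Multiplying $\lambda$ by a positive integer only rescales the central charges.
So Step~III, applied with $-B$, lifts the half-plane $\{\omega+zB\mid\Im z>0\}$,
with slicings at mutual distance at most $2d$.
By Lemma~\ref{lem:schwarz} we have $g(\bi u)\le C_d/u$, where $C_d$ depends only on $d$.
Lemma~\ref{lem:sub} gives
\[
    m_u\ge\epsilon^{C_d}\,m_\epsilon\ge\epsilon^{C_d}\kappa\,\ell_\omega,\qquad\epsilon\le u\le1 .
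\]
Thus the lifts of the paths for all rational $\lambda\in\Sigma$ have a common support constant.
Every $\lambda\in\Sigma$ is a limit of rational points, so by (S1) its path lifts as well.
Define $\sigma_\lambda$ to be the end point.

Lifts of paths along a local homeomorphism depend continuously on the path,
so $\lambda\mapsto\sigma_\lambda$ is continuous.
It is holomorphic because $Z_\lambda$ is, and unique by (S1).
The inclusion $\hC\subset\sli_\lambda[-d/2,d/2]$ is \eqref{eq:window} with $\theta=\frac12$
for rational $\lambda$, and follows by continuity in general.
This proves Theorem~A.\qed

%=========================================================
\section{Wall-crossing for symplectic resolutions}\label{sec:wall}
%=========================================================
\subsection{Chambers and localization}
Let $X\to X_0=\operatorname{Spec}\CC[X]$ be a conical symplectic resolution.
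This means that the map is a projective resolution, and that a $\CC^*$-action on $X$ contracts $X_0$
to a point and scales the symplectic form with positive weight.
Let $\Pi$ be the image of $\operatorname{Pic}X$ in $\hs=H^2(X,\CC)=N^1(X)_\CC$.
We recall the following from \cite{Na,Ka,BPW}; a summary is given in \cite[\S2]{Lo}.
\begin{itemize}
\item[(R1)] There is a finite arrangement of rational hyperplanes in $\hs$,
with complement $\hs_{\reg}$, preserved by a finite reflection group $W$.
Each real chamber $\Ch$ is the ample cone of a conical symplectic resolution $X_\Ch$ of $X_0$,
under an identification of its $H^2$ with $\hs$.
Replacing $\Ch$ by $w\Ch$ only changes this identification by $w$.
The fibres of $X_\Ch\to X_0$ have dimension at most $d$.
\item[(R2)] For $c\in\hs$ there is an equivariant quantization $\A_c$ of each $X_\Ch$.
It has no higher cohomology, and the algebra $A_c=\Gamma(\A_c)[\hbar^{-1}]$ is independent of $\Ch$
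\cite[\S3.3]{BPW}.
\item[(R3)] For $\xi\in\Pi$, the line bundle $\OO(\xi)$ quantizes to an invertible
$(\A_{c+\xi},\A_c)$-bimodule $T_\xi$.
If $\xi$ is nef on both $X_\Ch$ and $X_{\Ch'}$, then $\OO(\xi)$ has no higher cohomology on either,
and the two right $A_c$-modules $\Gamma(T_\xi)[\hbar^{-1}]$ are isomorphic
\cite[\S6.3, Proposition~6.26]{BPW}.
\item[(R4)] Let $\eta\in\Pi\cap\hs_{\reg}$.
For all but finitely many $k\in\ZZ$, derived localization holds on $X_\Ch$ at $c_0+k\eta$
\cite[Theorem~4.17]{BPW}.
If $\eta\in\Ch$ and $k\gg0$, abelian localization holds \cite[Corollary~B.1]{BPW}.
\end{itemize}
In (R4), localization means that invariant global sections give a derived, respectively abelian,
equivalence from \emph{equivariant} coherent modules to finitely generated modules
over the algebra of invariant sections. That algebra then has finite global dimension.
Our modules carry no equivariant structure, so we need a variant.

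Let $\hC_\Ch\subset\D_\Ch$ be the categories attached to $(X_\Ch,\A_{c_0})$.
Tensoring with $T_\xi$ identifies them with the categories for $c_0+\xi$,
and acts on reductions by $\otimes\,\OO(\xi)$.

\begin{lemma}\label{lem:loc}
If derived localization holds at $c$, then $\RG\colon\D^b(\W_c)\to\per A_c$ is an equivalence.
An object has holonomic, properly supported cohomology if and only if its image has
finite-dimensional cohomology over $\CC((\hbar))$.
Moreover, $\hC_\Ch$ has finitely many simple objects.
\end{lemma}
\begin{proof}
Every coherent module is a quotient of a sum of quantized line bundles,
and the homological dimension is finite.
So these line bundles generate $\D^b(\W_c)$ as a thick subcategory.
They are equivariant, and hence lie in the thick subcategory generated by $\W_c$.
As $\D^b(\W_c)$ has a bounded t-structure, it is idempotent complete. This gives the equivalence.

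Properly supported objects have finite-dimensional $\RG$.
Conversely, if $\RG(E)$ is finite-dimensional, then so is $\RG(T_\xi\otimes E)$ for every $\xi$,
by the generation statement.
Taking $\xi$ sufficiently ample shows that the cohomology of $E$ is supported over
finitely many points of $X_0$. It is holonomic by (R1).

Now take $c\in c_0+\Pi$ where abelian localization holds.
The quantized line bundles then have finite resolutions by summands of free $\W_c$-modules,
so $\W_c$ is a projective generator.
Hence simple objects of $\hC_\Ch$ give distinct finite-dimensional simple $A_c$-modules.
Their characters are linearly independent traces $\Gamma(\A_c)\to\CC[[\hbar]]$.
Saturating their span and reducing modulo $\hbar$ bounds their number by
$\dim\CC[X]/\{\CC[X],\CC[X]\}$. This dimension is finite by \cite{ES}, where the counting argument also appears.
\end{proof}

\subsection{Wall-crossing equivalences}
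Let $\Ch$ and $\Ch'$ be chambers with a common open facet $\Delta$.
In this subsection and the next, we write $X,\hC,\D$ and $X',\hC',\D'$ for the corresponding data.
Choose $\eta\in\Pi\cap\Ch$ and a sufficiently divisible $\nu\in\Pi\cap\Delta$.
By the base point free theorem, $\nu$ is the pull-back of a very ample class under contractions
$f\colon X\to Y$ and $f'\colon X'\to Y'$.
The class $\eta$ is $f$-ample and $-\eta$ is $f'$-ample.

Let $\hC_j\subset\hC$ be the Serre subcategory of modules with $\dim f(\supp M)\le d-j$,
and $\D_j\subset\D$ the subcategory of objects with cohomology in $\hC_j$.
Then $\D_0=\D$ and $\D_{d+1}=0$.
The quotient $\D_j/\D_{j+1}$ has a bounded t-structure with heart $\hC_j/\hC_{j+1}$ (cf. \cite{CR}).
Define $\hC'_j$ and $\D'_j$ in the same way.
For $M\in\hC_j\setminus\hC_{j+1}$ we have
\begin{equation}\label{eq:order}
    Z_{\nu+x\eta}(M)=x^j\bigl(\kappa_M+O(x)\bigr),\qquad\kappa_M>0 .
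\end{equation}
Similarly, $Z_{\nu+x\eta}$ is $O(x^j)$ on $\D'_j$.

For $k\gg0$, Lemma~\ref{lem:loc} applies to both $X$ and $X'$ at $c_0-k\eta$.
We obtain \emph{wall-crossing equivalences}
\[
    \Phi_k=T_{k\eta}\circ\RG_{X'}^{-1}\circ\RG_X\circ T_{-k\eta}\colon\ \D\longrightarrow\D' .
\]
The next statement is a version of the perversity theorems of \cite{BL,Lo}.
We need it for an arbitrary parameter and together with central charges, so we include a proof.

\begin{proposition}\label{pp:perverse}
For a suitable large $k$, the equivalence $\Phi=\Phi_k$ satisfies the following.
\begin{enumerate}
\item $Z_\lambda\circ\Phi=Z_\lambda$ for all $\lambda\in\hs$.
\item $\Phi(\D_j)=\D'_j$ and $\Phi(\D_j\cap\D^{\ge0})\subset\D'^{\,\ge j}$.
\item The functor $\Phi[j]\colon\D_j/\D_{j+1}\to\D'_j/\D'_{j+1}$ is t-exact.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $e^i(E,\xi)$ be the dimension of $H^i\RG(T_\xi\otimes E)$ over $\CC((\hbar))$.
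For any model, it is at most $\dim H^i(\gr E\otimes\OO(\xi))$, and the alternating sums agree.
This sum is a polynomial $P_E(\xi)$ whose part of degree $d$ is $Z_\xi(E)/d!$.
On the thick subcategory generated by $\W_c$ we have
$\RG(T_\xi\otimes-)=\RG(T_\xi)[\hbar^{-1}]\otimes^{\mathrm L}_{A_c}\RG(-)$. So (R3) gives
\begin{equation}\label{eq:e}
    e^i(E,\xi-k\eta)=e^i(\Phi_kE,\xi-k\eta)\qquad\text{for }\xi\in\Pi\cap\overline\Delta .
\end{equation}

(1) Choose an integer $a>0$ with $\zeta=a\nu-\eta\in\Ch'$.
For $k\gg0$, each of the finitely many simples $M'\in\hC'$ has
$e^0(M',k\zeta)\ge\kappa k^d$ and $e^i(M',k\zeta)=0$ for $i\ne0$.
Each simple $M\in\hC$ has $\sum_ie^i(M,k\zeta)=O(k^d)$.
By \eqref{eq:e}, the total length of the cohomology of $\Phi_kM$ is bounded independently of $k$.
So there is an infinite set of $k$ for which $\Phi_k$ induces the same map of Grothendieck groups.
We take $k$ in this set.
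By \eqref{eq:e}, the polynomials $P_E$ and $P_{\Phi E}$ agree on infinitely many parallel hyperplanes.
Hence they are equal.

(2), (3) For each simple $M\in\hC$, fix a lattice with reduction $F$ and a model with reduction
$(\DD G)[-d]$, as in Lemma~\ref{lem:models}.
For each simple $M'\in\hC'$, fix a lattice with reduction $F'$.
Take $k$ so large that all $G(k\eta)$ are $f$-acyclic, and all $F'(-k\eta)$ are $f'$-acyclic and
$f'$-generated. Abbreviate $e^i(E)=e^i(E,b\nu-k\eta)$, as a function of $b\gg0$.
On $\hC'$ only $e^0$ is nonzero, and it has degree exactly $d-j$ on $\hC'_j\setminus\hC'_{j+1}$.
Thus \eqref{eq:e} gives $e^0(H^i\Phi M)=e^i(M)$.

Let $M\in\hC_j\setminus\hC_{j+1}$ be simple.
The sheaf $R^if_*F(-k\eta)$ has support of dimension at most $d-i$.
So $e^i(M)=O(b^{d-i})$, which means $H^i\Phi M\in\hC'_i$.
Using the second model and Serre duality, we get
\[
    e^i(M)\le\dim H^{d-i}\bigl(Y,f_*G(k\eta)\otimes\OO(-b\nu)\bigr).
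\]
This vanishes for $i<j$, because the support has dimension at most $d-j$.
So $H^i\Phi M=0$ for $i<j$.

It follows that $\Phi(\D_j)\subset\D'_j$, that the second half of (2) holds,
and that the functor in (3) is t-exact.
By (1) and \eqref{eq:order}, $\Phi M\notin\D'_{j+1}$.
So this functor kills no simple object of the heart, and hence no nonzero object.
Therefore $\Phi$ maps $\D_j\setminus\D_{j+1}$ into $\D'_j\setminus\D'_{j+1}$ for all $j$,
which gives $\Phi(\D_j)=\D'_j$.
\end{proof}

\subsection{A half-turn around a wall}
We identify $\D$ with $\D'$ by $\Phi$. Both t-structures restrict to each $\D_j$.
Proposition~\ref{pp:perverse}(2), and its left orthogonal in $\D_j$, give
\begin{equation}\label{eq:incl}
    \D_j\cap\D^{\ge0}\subset\D'^{\,\ge j},\qquad\D_j\cap\D'^{\,\le0}\subset\D^{\le-j}.
\end{equation}
We interpolate between $\hC$ and $\hC'$ in the way that perverse coherent sheaves \cite{AB}
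interpolate between the standard t-structure and its dual.
A \emph{perversity} is a function $q\colon\{0,\dots,d\}\to\ZZ$ with $q(j+1)-q(j)\in\{0,1\}$. Put
\[
    \cU_j=\D_j\cap\D'^{\,\le j-q(j)},\qquad\cV_j=\D_j\cap\D^{\ge1-q(j)},
\]
and let $\cU^q$ and $\cV^q$ be the extension closures of $\bigcup_j\cU_j$ and $\bigcup_j\cV_j$.

\begin{lemma}\label{lem:hearts}
The pair $(\cU^q,\cV^q[1])$ is a bounded t-structure.
Its heart $\hC^q$ has finite length and finitely many simples.
Each simple lies in some $\D_j$ and is isomorphic in $\D_j/\D_{j+1}$ to $M[q(j)]$,
for a simple $M\in\hC_j\setminus\hC_{j+1}$.
\end{lemma}
\begin{proof}
Both $q(j)$ and $j-q(j)$ are non-decreasing.
By \eqref{eq:incl}, $\cV_i\subset\D'^{\,>j-q(j)}$ for $i\ge j$, and $\cU_j\subset\D^{\le-q(i)}$ for $i\le j$.
So $\Hom(\cU_j,\cV_i)=0$ in all cases.

Let $E\in\D_j$. Truncation for $\hC'$ gives a triangle $E_1\to E\to E_2$
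with $E_1\in\cU_j$ and $E_2\in\D'^{\,>j-q(j)}$.
Truncation for $\hC$ gives $E_3\to E_2\to E_4$ with $E_3\in\D^{\le-q(j)}$ and $E_4\in\cV_j$.
By Proposition~\ref{pp:perverse}(3), $E_3\in\D_{j+1}$.
By descending induction on $j$, $E$ is an extension of an object of $\cV^q\cap\D_j$
by an object of $\cU^q\cap\D_j$.
So we have a t-structure that restricts to each $\D_j$.
It lies between two shifts of the standard one, so it is bounded.
On $\D_j/\D_{j+1}$ it induces the standard t-structure shifted by $q(j)$.
Hence the categories $\hC^q_j=\hC^q\cap\D_j$ form a filtration by Serre subcategories,
with quotients $(\hC_j/\hC_{j+1})[q(j)]$.

Let $M\in\hC_j\setminus\hC_{j+1}$ be simple.
Its lowest cohomology for $\hC'$ lies in degree $j$. Let $M'$ be a simple subobject of it.
We get a nonzero map $M'[-j]\to M$.
If $M'$ were in $\hC'_{j+1}$, then \eqref{eq:incl} would give $M'[-j]\in\D^{\le-1}$, which is impossible.
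So this map is an isomorphism in $\D_j/\D_{j+1}$. Its shift
\[
    M'[q(j)-j]\longrightarrow M[q(j)]
\]
has source in $\cU^q$ and target in $\cV^q[1]$.
Let $S\in\hC^q_j$ be the image of the induced map on zeroth cohomology for $\hC^q$.

By orthogonality to $\cV_{j+1}$ and $\cU_{j+1}[1]$, any $N\in\hC^q_{j+1}$ lies in
$\D^{\le-q(j)}\cap\D'^{\,\ge j-q(j)}$.
Since $M$ and $M'$ are simple and do not lie in $\D_{j+1}$, we obtain
\[
    \Hom(N,M[q(j)])=0=\Hom(M'[q(j)-j],N).
\]
So $S$ has no nonzero subobject or quotient in $\hC^q_{j+1}$.
It is simple in the quotient category, and therefore simple.

Finally, let $E\in\hC^q_j\setminus\hC^q_{j+1}$.
In the quotient category it receives a nonzero map from one of these objects $S$.
This map is represented by an embedding $S\subset E/N$ with $N\in\hC^q_{j+1}$.
Descending induction on $j$, and induction on the length in the quotient,
give a finite filtration of $E$ by the simples just constructed.
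\end{proof}

Write $\sigma^\Ch$ and $\sigma^{\Ch'}$ for the families given by Theorem~A.

\begin{proposition}\label{pp:arc}
For small $\epsilon>0$, the arc $\lambda(\theta)=\nu+\epsilon e^{-\bi\pi\theta}\eta$, $0\le\theta\le1$,
lifts to a path in $\Stab\D$ from $\sigma^\Ch_{\nu+\epsilon\eta}$ to
$\Phi^{-1}\sigma^{\Ch'}_{\nu-\epsilon\eta}$.
\end{proposition}
\begin{proof}
Divide $[0,1]$ into finitely many closed intervals $I$, each with a number $\psi\in(-1,0)$ such that
$\psi+j\theta\notin\ZZ$ for all $\theta\in I$ and $0\le j\le d$.
Then $q(j)=\lceil\psi+j\theta\rceil$ is a perversity, independent of $\theta\in I$.
Let $S$ be a simple of $\hC^q$ in $\D_j\setminus\D_{j+1}$.
By \eqref{eq:order}, the phase of $Z_{\lambda(\theta)}(S)$ tends to
$q(j)-j\theta\in(\psi,\psi+1)$ as $\epsilon\to0$, uniformly on $I$.
There are finitely many simples.
So for small $\epsilon$ we get a continuous family of stability conditions over $I$,
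with central charge $Z_{\lambda(\theta)}$ and $\sli(\psi,\psi+1]=\hC^q$.

At a common end point, let $\psi<\psi'$ be the two numbers and $q,q'$ the perversities.
Then $q\le q'\le q+1$. So $\hC^{q'}$ is the tilt of $\hC^q$ at the torsion pair
$(\hC^q\cap\hC^{q'},\ \hC^q\cap\hC^{q'}[-1])$.
Central charges of nonzero objects have phase in $(\psi',\psi+1)$ on the torsion class,
and in $(\psi,\psi')$ on the torsion-free class.
These classes are closed under quotients and subobjects respectively.
Hence they lie in $\sli(>\psi')$ and $\sli(\le\psi')$ for the first stability condition.
This gives $\sli(\psi',\psi'+1]=\hC^{q'}$, so the two stability conditions coincide.

At $\theta=0$ we have $q=0$ and $\hC^q=\hC$.
At $\theta=1$ we have $q(j)=j$ and $\hC^q=\hC'$.
So both end points are standard.
\end{proof}

\subsection{Gluing the families}

\begin{proof}[Proof of Theorem~B]
For a chamber $\Ch$ and $x\in\RR$, consider the convex open set
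$O_{\Ch,x}=e^{\bi\pi x}(\Ch+\bi\hs_\RR)$. These sets cover $\hs_{\reg}$.
On $O_{\Ch,x}$ we have the family
\[
    \sigma^{\Ch,x}_\lambda=\sigma^\Ch_{e^{-\bi\pi x}\lambda}\langle dx\rangle\in\Stab\D_\Ch ,
\]
with central charge $Z_\lambda$. We compare these families in two cases.

First let $|x-x'|<1$. Then $\sigma^{\Ch,x}$ and $\sigma^{\Ch,x'}$ agree on their common domain.
Indeed, at $e^{\bi\pi(x+x')/2}\omega$ with $\omega\in\Ch$, both equal $\sigma_\omega\langle d(x+x')/2\rangle$.

Next let $\Ch,\Ch'$ share the facet $\Delta$,
and let $\alpha$ be a linear form that vanishes on $\Delta$ and is positive on $\Ch$.
Each point of the convex set
\[
    \{\lambda\mid\Re\lambda\in\Delta,\ \Im\alpha(\lambda)<0\}
\]
lies in $O_{\Ch,-x}\cap O_{\Ch',x}$ for all small $x>0$.
By the first case, the germs of $\Phi\sigma^{\Ch,-x}$ and $\sigma^{\Ch',x}$ at this point
are independent of $x$. So they define two continuous lifts over this set.
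They agree at $\nu-\bi\epsilon\eta$ by Proposition~\ref{pp:arc},
since the two halves of that arc lie in $O_{\Ch,0}$ and $O_{\Ch',0}$.
Hence they agree everywhere on the set. The same holds after any rotation.

Return to the original category $\D$.
Say that a germ of a lift to $\Stab\D$ has \emph{type $(\Ch,x)$} if it is a germ of $\Psi\sigma^{\Ch,x}$,
where $\Psi\colon\D_\Ch\to\D$ is a composite of the equivalences $\Phi$ and their inverses.
We claim that on $O_{\Ch,x}\cap O_{\Ch'',x''}$ the germs of the two types are the same.
The intersection is convex, so it is enough to check this at one general point $\lambda$.
As $y$ moves from $x$ to $x''$, the point $\Re(e^{-\bi\pi y}\lambda)$ crosses the walls one at a time.
The claim now follows from the two cases above.

Every such germ at a point of $O_{\Ch,x}$ therefore extends over all of $O_{\Ch,x}$.
So these germs form a covering space of $\hs_{\reg}$,
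and the family of Theorem~A extends to the universal cover.
Two germs at the same point differ by an autoequivalence $\Psi_2\Psi_1^{-1}$.
By uniqueness of lifts, this describes the action of the deck transformations.

Finally, let $c_0\in\Pi$ and $w\in W$. Then $w^{-1}c_0-c_0\in\Pi$.
So (R1) and (R3) give an equivalence $\D_\Ch\cong\D_{w\Ch}$ that preserves the hearts
and turns $Z_\lambda$ into $Z_{w\lambda}$.
By the uniqueness in Theorem~A, it sends $\sigma^{\Ch,x}_\lambda$ to $\sigma^{w\Ch,x}_{w\lambda}$.
Hence the stability conditions over $\lambda$ and over $w\lambda$ lie in one orbit of $\Aut\D$.
\end{proof}

%=========================================================
\end{document}
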